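\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\ccal}{\mathcal{C}}
\newcommand{\hcal}{\mathcal{H}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\numberwithin{equation}{section}

\newtheorem{theo}{{\sc Theorem}}
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}
\newenvironment{rem}{\medskip\noindent{\it Remark:\/} }{\medskip}

\title[Measuring the critical set of a harmonic function]
{Measuring the critical set of a harmonic function by holomorphic extension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $u$ be a harmonic function on a ball in $\R^n$, $n\geq 3$, with doubling index $N$. We prove that the $(n-2)$-dimensional measure of its critical set, counted with multiplicity, is $O(N^2\log N)$. The exponent $2$ is optimal. This gives the bound conjectured by F.-H. Lin up to one logarithm; the best earlier bound known to us is exponential in $N^2$. The result holds for elliptic equations with real analytic coefficients. It follows that the singular set of a Laplace eigenfunction of frequency $\lambda$ on a closed real analytic manifold has measure $O(\lambda^2\log\lambda)$.
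\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the size of the critical set of a non-constant real solution of
\begin{equation}\label{EQ}
Lu:=\sum_{i,j=1}^n a^{ij}(x)\,\partial_i\partial_j u+\sum_{i=1}^n b^i(x)\,\partial_i u=0\quad\mbox{in } B_2\subset\R^n,\qquad n\geq 3.
\end{equation}
Here $B_r$ is the ball of radius $r$ about the origin. The coefficients are real analytic near $\overline{B_2}$, and $(a^{ij})$ is symmetric and positive definite. The main example is the Euclidean Laplacian. The critical set is
$$\ccal_u=\{x:\nabla u(x)=0\},$$
and the multiplicity $m(x)\geq1$ of $x\in\ccal_u$ is the order to which $\nabla u$ vanishes at $x$. We measure the growth of $u$ by a number $N\geq2$ such that
\begin{equation}\label{DOUBLING}
\sup_{B_2}|\nabla u|\leq e^N\sup_{B_1}|\nabla u|<\infty .
\end{equation}
It plays the role of the degree of a polynomial. The set $\ccal_u$ has codimension at least two, and the question we address is how fast its Hausdorff measure $\hcal^{n-2}$ can grow with $N$.

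\begin{theo}\label{MAIN}
Let $u$ be a non-constant solution of (\ref{EQ}) satisfying (\ref{DOUBLING}). Then
$$\hcal^{n-2}(\ccal_u\cap B_1)\leq\int_{\ccal_u\cap B_1}m\,d\hcal^{n-2}\leq C\,N^2\log N,$$
where $C$ depends only on $L$.
\end{theo}

There are harmonic functions for which the left side is at least $cN^2$ (see \S\ref{EXAMPLES}). Thus the largest possible measure of the critical set of a harmonic function is $N^{2+o(1)}$ in every dimension $n\geq3$.

In 1991, Lin \cite{L} proved that the nodal set of a solution of an analytic equation has $(n-1)$-measure $O(N)$. He conjectured that the singular set $\{u=0\}\cap\ccal_u$ has $(n-2)$-measure $O(N^2)$. The same bound is expected for the whole critical set; see \cite{NV,LM}. The conjecture is usually phrased with Almgren's frequency or with the doubling index of $u$ itself. Our hypothesis covers that formulation: if $u$ solves the equation in $B_3$ and vanishes somewhere in $B_1$, then $\sup_{B_1}|u|\leq2\sup_{B_1}|\nabla u|$ and $\sup_{B_2}|\nabla u|\leq C\sup_{B_3}|u|$.

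Local finiteness of the measure was proved in dimension three in \cite{HON}, and in all dimensions in \cite{HHL,HHON}, with no explicit dependence on $N$. Building on \cite{CNV}, Naber and Valtorta \cite{NV} obtained the effective bound $e^{CN^2}$. Their theorem allows Lipschitz coefficients and also controls Minkowski content, and in these respects it is more general than ours. To our knowledge, however, no polynomial bound has been available even for harmonic functions in $\R^3$. We stress that we do not reach the conjecture in its exact form: the factor $\log N$ remains, and our method requires analytic coefficients.

Theorem \ref{MAIN} applies to eigenfunctions after adding a variable.

\begin{cor}\label{EIG}
Let $M$ be a closed connected real analytic Riemannian manifold of dimension $d\geq2$. Let $\phi\not\equiv0$ be real with $-\Delta\phi=\lambda^2\phi$, $\lambda\geq2$, and let $\Sigma_\phi=\{\phi=0,\ d\phi=0\}$. Then
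$$\int_{\Sigma_\phi}(\ord_x\phi-1)\,d\hcal^{d-2}(x)\leq C_M\,\lambda^2\log\lambda .$$
\end{cor}

On surfaces, the bound $O(\lambda^2)$ is due to Donnelly--Fefferman \cite{DF2} and Dong \cite{D}. The content of the corollary lies in dimensions $d\geq3$.

Both statements follow from an estimate on the failure of $\log|\nabla u|$ to be subharmonic. Let $g$ be the metric whose inverse is $(a^{ij})$, and write $t_-=\max(-t,0)$.

\begin{theo}\label{BASIC}
Under the hypotheses of Theorem \ref{MAIN},
$$\int_{B_1\setminus\ccal_u}\big(\Delta_g\log|\nabla u|_g\big)_-\,dx\leq C\,N^2\log N .$$
\end{theo}

Our starting point is the method by which Toth and Zelditch \cite{TZ}, following \cite{DF,L}, count boundary zeros and boundary critical points of eigenfunctions. One continues the function holomorphically to a complex neighborhood of fixed size, bounds its growth there, and converts the growth into a count of complex zeros by a Jensen-type formula. The real zeros are among those counted. This does not apply directly in codimension two, because growth does not control the number of common zeros of two holomorphic functions \cite{CS}. It does control the {\it average} number of solutions of a randomly perturbed system, at a price which increases as the perturbation becomes smaller. This is a form of the Chern--Levine--Nirenberg inequality \cite{CLN}; a related way around the counterexample of \cite{CS} is the coarse count of \cite{BPPPSS}.

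We therefore apply the method not to the equation $\nabla u=0$, but to the Jacobians which govern $\Delta\log|\nabla u|$. The use of such a logarithm to count singular points goes back to Dong \cite{D}. Where $|\nabla u|\geq e^{-CN\log N}$, counting solutions of two random equations gives the bound $N^2\log N$. The new step concerns the remaining set, on which no such count is good enough. There we use the fact that $\log|\nabla u|$ can be strictly superharmonic, for a harmonic $u$, only where the Hessian has rank at least three. This brings in a Jacobian of order {\it three} raised to the power $2/3$. We estimate it by counting solutions of three random equations, and H\"older's inequality then gains a power of the volume of the set, which is very small.

The article is arranged as follows. Section \ref{EXAMPLES} contains examples. In \S\ref{AC} we continue the gradient to the complex domain and bound its sublevel sets. In \S\ref{GROWTH} we pass from growth to zeros, and from zeros to integrals of Jacobians. The pointwise inequalities for $\Delta_g\log|\nabla u|_g$ are proved in \S\ref{BOCHNER}. Theorem \ref{BASIC}, Theorem \ref{MAIN} and Corollary \ref{EIG} are proved in \S\ref{PFBASIC}, \S\ref{PFMAIN} and \S\ref{PFEIG}. Throughout, $c$ and $C$ denote positive constants which depend only on $L$ and may change from line to line.

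\section{Examples}\label{EXAMPLES}

\subsection{A grid of critical planes}
For $k\geq2$ the function
$$u_k(x)=e^{\sqrt2\,kx_3}\sin kx_1\,\sin kx_2$$
is harmonic in $\R^n$ and satisfies (\ref{DOUBLING}) with $N=4k$. Its gradient vanishes on the $(n-2)$-planes $x_1,x_2\in\frac{\pi}{k}\Z$. Hence $\hcal^{n-2}(\ccal_{u_k}\cap B_1)\geq cN^2$. In the same way, the eigenfunctions $\sin kx_1\sin kx_2$ of a flat torus show that the exponent in Corollary \ref{EIG} is optimal.

\subsection{Two holomorphic equations}
The map $(z_1,z_2)\mapsto(z_1,e^{-2k}\sin kz_2)$ is bounded on the bidisc of radius $2$ uniformly in $k$, and has size about $1$ on the real unit square. Yet it has about $k$ real zeros there. So a bound on common zeros cannot come from growth alone. The zeros of this map disappear under a perturbation much larger than $e^{-k}$, which illustrates the logarithmic price in Proposition \ref{JENSEN}.

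\subsection{An axis of high order}
For $u=\Re(x_1+ix_2)^{N+1}$ one has $|\nabla u|=(N+1)(x_1^2+x_2^2)^{N/2}$. The set where $|\nabla u|\leq e^{-s}\sup_{B_1}|\nabla u|$ has volume comparable to $e^{-2s/N}$. Thus the rate in Lemma \ref{REMEZ} below is the true one, and that set becomes polynomially small in $N$ only when $s$ is of order $N\log N$. This is the source of our logarithm.

\section{Holomorphic extension of the gradient}\label{AC}

Let $e_i=\sum_j(a^{1/2})_{ij}\partial_j$, where $a=(a^{ij})$. This is a real analytic orthonormal frame for $g$. We put
$$G=(e_1u,\dots,e_nu),\qquad h=\log|G|,\qquad \nu=G/|G|,$$
so that $|G|=|\nabla u|_g$, and $h,\nu$ are real analytic off $\ccal_u$. We write $\D_r$ for the disc of radius $r$ about $0$ in $\C$, and $I=[-1,1]^n$. Most of the work takes place in the following normalized situation, where $N\geq2$:
\begin{equation}\label{STAR}
\begin{gathered}
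G\mbox{ extends holomorphically to }\D_{20n}^n,\mbox{ with }|G|\leq1\mbox{ there,}\\
\mbox{and }|G(x_0)|\geq e^{-N}\mbox{ at some point }x_0\in I .
\end{gathered}
\end{equation}

\subsection{Sublevel sets}
We begin with a standard form of Cartan's estimate.

\begin{lem}\label{CARTAN}
Let $\psi\leq0$ be subharmonic on $\D_{4r}$, and suppose that $\psi(\zeta_0)\geq-K$ for some $|\zeta_0|\leq r$ and $K>0$. Let $\sigma$ be normalized length on $[-r,r]$ or normalized area on $\D_r$. Then $\int e^{c|\psi|/K}d\sigma\leq C$, with absolute constants. In particular $\int|\psi|\,d\sigma\leq C|\psi(\zeta_0)|$.
\end{lem}

\begin{proof}
Take $r=1$. By the Riesz representation, $-\psi=P+\int\gamma(\cdot,w)\,d\mu(w)$, where $P\geq0$ is harmonic, $\mu\geq0$, and $\gamma(\zeta,w)=\log\frac{|16-\zeta\bar w|}{4|\zeta-w|}$. Let $|\zeta|\leq1$. Harnack's inequality gives $P(\zeta)\leq CP(\zeta_0)$, and also $\gamma(\zeta,w)\leq C\gamma(\zeta_0,w)$ when $|w|\geq2$. For $|w|<2$ we have $\gamma(\zeta_0,w)\geq\log\frac76$, so that $\mu(\D_2)\leq C_1K$. Therefore
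$$|\psi(\zeta)|\leq CK+\int_{\D_2}\log\frac5{|\zeta-w|}\,d\mu(w).$$
If $\mu(\D_2)=0$ we are done. Otherwise, by convexity of the exponential, $e^{|\psi(\zeta)|/(2C_1K)}$ is at most a constant times the $\mu$-average of $|\zeta-w|^{-1/2}$ over $w\in\D_2$. The $\sigma$-integral of $|\zeta-w|^{-1/2}$ is bounded uniformly in $w$.
\end{proof}

\begin{lem}\label{REMEZ}
Assume (\ref{STAR}). Then for $s>0$ and $0\leq k\leq n$,
\begin{gather}
\big|\{x\in I:|G(x)|\leq e^{-s}\}\big|\leq Ce^{-cs/N},\label{VOL}\\
\int_{\D_5^k\times[-1,1]^{n-k}}\big|\log|G|\big|\leq CN.\label{LONE}
\end{gather}
In (\ref{LONE}) the measure is Lebesgue measure, and any $k$ of the coordinates may be taken to be the complex ones.
\end{lem}

\begin{proof}
For a real unit vector $\theta$, apply Lemma \ref{CARTAN} to $\psi(\zeta)=\log|G(x_0+\zeta\theta)|$ with $r=2\sqrt n$ and $\zeta_0=0$. The set of $t\in[0,r]$ with $|G(x_0+t\theta)|\leq e^{-s}$ has length at most $Ce^{-cs/N}$. Integration in polar coordinates about $x_0$ gives (\ref{VOL}). For (\ref{LONE}), apply the last assertion of Lemma \ref{CARTAN} with $r=5$ in each variable in turn. This bounds the integral by $C|\log|G(x_0)||$.
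\end{proof}

In particular $\ccal_u\cap I$ has Lebesgue measure zero.

\subsection{Reduction to the normalized situation}\label{REDUCTION}
Let $u$ satisfy (\ref{EQ}) and (\ref{DOUBLING}). The analytic regularity theorem \cite{MN} gives $|\partial^\alpha w|\leq C^{|\alpha|+1}\alpha!\sup_{B_2}|w|$ on $\overline{B_{3/2}}$ for every solution $w$. We apply it to $w=u-u(0)$. It follows that $G$ extends holomorphically to a complex neighborhood $U$ of $\overline{B_{3/2}}$ which depends only on $L$, and that $|G|\leq C\sup_{B_2}|\nabla u|$ on $U$. Multiplying $u$ by a constant, we arrange that $|G|\leq1$ on $U$ and $\sup_{B_1}|G|\geq ce^{-N}$.

Fix $r>0$ so small that $x+r\D_{20n}^n\subset U$ and $x+rI\subset B_{3/2}$ for $x\in B_{5/4}$, and that the cubes $x+\frac r2I$ with $x\in r\Z^n\cap B_{5/4}$ cover $B_1$. Consider the doubled cubes $Q_x=x+rI$. One of them contains a point where $|G|\geq e^{-CN}$.

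If $Q_x$ contains a point where $|G|\geq e^{-N'}$, with $N'\geq2$, then by (\ref{VOL}) we have $|G|>e^{-CN'}$ on more than half of $Q_x$. A cube whose center differs from $x$ by $r$ in one coordinate contains half of $Q_x$, so it contains a point where $|G|>e^{-CN'}$. Any two centers are joined by a bounded number of such steps. Hence every $Q_x$ contains a point where $|G|\geq e^{-CN}$.

Translating and dilating $Q_x$ to $I$ replaces $L$ by one of finitely many operators of the same type. It is therefore enough to assume (\ref{STAR}) and to prove Theorem \ref{BASIC} with $I$ in place of $B_1$, and Theorem \ref{MAIN} with $\frac12I$ in place of $B_1$.

\section{Growth, zeros and Jacobians}\label{GROWTH}

For a smooth map $F$ we write $|\Lambda^kdF|$ for the square root of the sum of the squares of the $k\times k$ minors of its Jacobian matrix. The next proposition is the substitute, for systems, of the estimate of zeros by growth in \cite{TZ}.

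\begin{prop}\label{JENSEN}
Let $1\leq k\leq3$ and $k<p$. Let $F:\D_5^k\to\C^p$ be holomorphic, real at real points, and such that $\delta\leq|F|\leq2$, where $0<\delta\leq1$. Put $\omega=F/|F|$ on $[-1,1]^k$. Then
$$\int_{[-1,1]^k}|\Lambda^kd\omega|\,dx\leq C_p\Big(1+\log\frac1\delta\Big)^{k-1}\int_{\D_5^k}\big(1+\big|\log|F|\big|\big).$$
\end{prop}

\begin{proof}
Let $\xi_1,\dots,\xi_k$ be independent and uniformly distributed on the real unit sphere $S^{p-1}$. By the Crofton formula on the sphere and the area formula (see \cite{EK,F}),
\begin{equation}\label{CROFTON}
\int_{[-1,1]^k}|\Lambda^kd\omega|\,dx=\frac{|S^k|}2\;\E\,\#\{x\in[-1,1]^k:\ \xi_1\cdot F(x)=\dots=\xi_k\cdot F(x)=0\}.
\end{equation}
We bound the right side by counting complex solutions.

For $0\neq w\in\C^p$, one of $\Re w$, $\Im w$ has length at least $|w|/\sqrt2$, and $|\xi\cdot w|\geq\max(|\xi\cdot\Re w|,|\xi\cdot\Im w|)$. The logarithm of a coordinate function is integrable on the sphere, so
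\begin{equation}\label{AVLOG}
\E\,\big|\log|\xi\cdot w|\big|\leq\big|\log|w|\big|+C_p .
\end{equation}

Let $Z_0=\D_5^k$ and $Z_j=Z_{j-1}\cap\{\xi_j\cdot F=0\}$. Choose a point on each of the countably many irreducible components of $Z_{j-1}$. Since $F$ has no zeros, almost surely $\xi_j\cdot F$ vanishes at none of these points. Thus, almost surely, each $Z_j$ is empty or an analytic set of pure dimension $k-j$. The Poincar\'e--Lelong formula on $Z_{j-1}$ (see \cite[Ch.~III]{De}) says that $\frac i\pi\partial\bar\partial\big(\log|\xi_j\cdot F|\,[Z_{j-1}]\big)$ is the sum of the currents of integration over the components of $Z_j$, with positive integer multiplicities.

Test this current against $\chi_j\,(i\partial\bar\partial|z|^2)^{k-j}$, where $\chi_j\geq0$ is a fixed smooth function which equals $1$ on $\D_{5-j}^k$ and has compact support in $\D_{6-j}^k$. Let $V_j$ be the $2(k-j)$-dimensional volume of $Z_j\cap\D_{5-j}^k$. We obtain the Jensen-type inequality
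$$V_j\leq C\int_{Z_{j-1}\cap\D_{6-j}^k}\big|\log|\xi_j\cdot F|\big|\,d\hcal^{2(k-j+1)} .$$
Now $\xi_j$ is independent of $Z_{j-1}$. Averaging in $\xi_j$ and using (\ref{AVLOG}), we get
$$\E V_1\leq C_p\int_{\D_5^k}\big(1+\big|\log|F|\big|\big),\qquad \E V_j\leq C_p\Big(1+\log\frac1\delta\Big)\E V_{j-1}\quad(j\geq2).$$
Finally, $V_k$ is the number of points of $Z_k$ in $\D_{5-k}^k$, and this polydisc contains $[-1,1]^k$. So $\E V_k$ bounds the expectation in (\ref{CROFTON}).
\end{proof}

We apply this to the gradient with one constant component appended.

\begin{prop}\label{JAC}
Assume (\ref{STAR}). For real $s\geq1$ and integers $j\geq1$, with $E_j=\{x\in I:e^{-j-1}<|G(x)|\leq e^{-j}\}$, we have
\begin{align}
\int_{I\setminus\ccal_u}|d\nu|\,dx&\leq CN,\label{J1}\\
\int_{I\cap\{|G|>e^{-s}\}}|\Lambda^2d\nu|\,dx&\leq CNs,\label{J2}\\
\int_{E_j}\frac{|\Lambda^3dG|}{|G|^3}\,dx&\leq CNj^2.\label{J3}
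\end{align}
\end{prop}

\begin{proof}
Let $F_s=(G,e^{-s})$ and $\omega_s=F_s/|F_s|:I\to S^n$. On $\D_{20n}^n$ we have $e^{-s}\leq|F_s|\leq2$ and $|\log|F_s||\leq|\log|G||+1$. For $k\leq3$, apply Proposition \ref{JENSEN} in $k$ of the variables, and integrate over the remaining real variables by means of (\ref{LONE}). Summing over the choices of the $k$ variables gives
\begin{equation}\label{OMEGA}
\int_I|\Lambda^kd\omega_s|\,dx\leq CNs^{k-1},\qquad k=1,2,3.
\end{equation}

As $s\to\infty$, $d\omega_s\to(d\nu,0)$ pointwise off $\ccal_u$, so (\ref{J1}) follows from Fatou's lemma.

Write points of $S^n$ as $(w,t)\in\R^n\times\R$. Where $|G|>e^{-s}$, the map $\omega_s$ takes values in $\{|w|\geq1/\sqrt2\}$, and $\nu$ is its composition with $(w,t)\mapsto w/|w|$. The latter map has bounded derivative on that set. Hence $|\Lambda^2d\nu|\leq C|\Lambda^2d\omega_s|$, which gives (\ref{J2}).

On $E_j$, the map $\omega_j$ takes values in $\{t\geq1/\sqrt2\}$, and $e^jG$ is its composition with $(w,t)\mapsto w/t$. Hence $|\Lambda^3dG|\leq Ce^{-3j}|\Lambda^3d\omega_j|\leq C|G|^3|\Lambda^3d\omega_j|$ on $E_j$, which gives (\ref{J3}).
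\end{proof}

\section{The Laplacian of $\log|\nabla u|$}\label{BOCHNER}

For a symmetric matrix $S$, let $\sigma_2(S)=\frac12\big((\tr S)^2-|S|^2\big)$, where $|S|$ is the Hilbert--Schmidt norm. This is the sum of the principal $2\times2$ minors of $S$. The following one-sided bound is what makes the argument work.

\begin{lem}\label{RANK}
Let $A$ be a real symmetric $n\times n$ matrix of trace zero, with singular values $\alpha_1\geq\dots\geq\alpha_n$. Let $A'$ be the restriction of the quadratic form $A$ to a hyperplane. Then
$$\sigma_2(A')\leq C_n\,\alpha_1\alpha_3\leq C_n'\,(\alpha_1\alpha_2\alpha_3)^{2/3}.$$
\end{lem}

\begin{proof}
Since the trace vanishes, $\alpha_1\leq(n-1)\alpha_2$. Hence $\alpha_1\alpha_3\leq(n-1)\alpha_2^2$, and multiplying by $(\alpha_1\alpha_3)^2$ gives the second inequality.

The first is clear if $\alpha_1\leq(n-2)\alpha_3$, because $|\sigma_2(A')|\leq C_n\alpha_1^2$. Otherwise the two eigenvalues of largest modulus have opposite signs, again because the trace vanishes. So $A=\pm(\alpha_1pp^T-\alpha_2qq^T)+R$, where $p,q$ are orthonormal and $R$ has operator norm $\alpha_3$. If $p',q'$ are the projections of $p,q$ to the hyperplane, then
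$$\sigma_2\big(\pm(\alpha_1p'p'^T-\alpha_2q'q'^T)\big)=-\alpha_1\alpha_2|p'\wedge q'|^2\leq0 .$$
Since $\sigma_2$ is a quadratic form, adding the restriction of $R$ changes its value by at most $C_n\alpha_1\alpha_3$.
\end{proof}

\begin{prop}\label{POINTWISE}
At every point of $I\setminus\ccal_u$,
\begin{align}
(\Delta_gh)_-&\leq C\big(1+|d\nu|+|\Lambda^2d\nu|\big),\label{P2}\\
(\Delta_gh)_-&\leq C\Big(1+|d\nu|+\Big(\frac{|\Lambda^3dG|}{|G|^3}\Big)^{2/3}\Big).\label{P3}
\end{align}
\end{prop}

\begin{proof}
We compute in the frame $e_1,\dots,e_n$. Using it in place of the coordinate frame changes $|d\nu|$, $|\Lambda^2d\nu|$ and $|\Lambda^3dG|$ by bounded factors only.

The equation has the form $\Delta_gu=Xu$ for a real analytic vector field $X$. Let $H$ be the matrix of the covariant Hessian of $u$, and put
$$A=|G|^{-1}\Big(H-\frac{\tr H}n\,\mathrm{Id}\Big),\qquad D=|G|^{-1}(e_jG_i)_{ij}.$$
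Then $A$ is symmetric with trace zero. Since $\tr H=O(|G|)$ and $H_{ij}=e_jG_i+O(|G|)$,
\begin{equation}\label{DA}
H/|G|=A+O(1),\qquad D=A+O(1).
\end{equation}
Bochner's formula reads
$$\tfrac12\Delta_g|G|^2=|H|^2+\langle\nabla u,\nabla(Xu)\rangle+\mathrm{Ric}(\nabla u,\nabla u),$$
and the last two terms are $O(|G||H|+|G|^2)$. Also $\nabla|G|=H\nu$. Therefore
$$\Delta_gh=\frac{\frac12\Delta_g|G|^2-2|H\nu|^2}{|G|^2}=|A|^2-2|A\nu|^2+O(1+|A|).$$
In an orthonormal basis whose last vector is $\nu$, write
$$A=\begin{pmatrix}A'&v\\ v^T&-\tr A'\end{pmatrix}.$$
Then $|A|^2-2|A\nu|^2=|A'|^2-(\tr A')^2$, so that
\begin{equation}\label{SIGMA}
-\Delta_gh=2\sigma_2(A')+O(1+|A|).
\end{equation}

Let $P$ be the orthogonal projection onto $\nu^\perp$. Then $d\nu=PD=PA+O(1)$. The nonzero rows of $PA$ form the block $(A'\ \ v)$, which determines $A$. Hence
\begin{equation}\label{ABOUND}
|A|\leq C|PA|\leq C(1+|d\nu|).
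\end{equation}
Each principal $2\times2$ minor of $A'$ is a minor of $PA$, so $|\sigma_2(A')|\leq C(1+|d\nu|+|\Lambda^2d\nu|)$. With (\ref{SIGMA}) and (\ref{ABOUND}) this proves (\ref{P2}).

Let $\alpha_i$ and $\delta_i$ be the singular values of $A$ and of $D$, in decreasing order. By (\ref{DA}), $|\alpha_i-\delta_i|\leq C_0$. If $\alpha_3\leq2C_0$, then Lemma \ref{RANK} and (\ref{ABOUND}) give $\sigma_2(A')\leq C(1+|d\nu|)$. If $\alpha_3>2C_0$, then $\alpha_i\leq2\delta_i$ for $i=1,2,3$, and Lemma \ref{RANK} gives
$$\sigma_2(A')\leq C(\delta_1\delta_2\delta_3)^{2/3}\leq C\big(|\Lambda^3dG|/|G|^3\big)^{2/3}.$$
In both cases (\ref{P3}) follows from (\ref{SIGMA}) and (\ref{ABOUND}).
\end{proof}

\begin{rem}
For a Euclidean harmonic function there is no error term in (\ref{SIGMA}), and $2\sigma_2(A')$ is the scalar curvature of the level hypersurface. This form of Bochner's identity is well known; see for instance Stern \cite{S}.
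\end{rem}

\section{Proof of Theorem \ref{BASIC}}\label{PFBASIC}

By \S\ref{REDUCTION} we may assume (\ref{STAR}). Let $s\geq1$ be an integer, to be chosen below. We split $I\setminus\ccal_u$ into the set $\{|G|>e^{-s}\}$ and the sets $E_j$ with $j\geq s$. We use (\ref{P2}) on the first set and (\ref{P3}) on the others. By (\ref{J1}), the terms $1+|d\nu|$ contribute at most $CN$ in total.

\subsection{The range $|G|>e^{-s}$}
By (\ref{J2}), the term $|\Lambda^2d\nu|$ contributes at most $CNs$.

\subsection{The range $|G|\leq e^{-s}$}
By H\"older's inequality and (\ref{J3}),
$$\int_{E_j}\Big(\frac{|\Lambda^3dG|}{|G|^3}\Big)^{2/3}dx\leq C(Nj^2)^{2/3}|E_j|^{1/3}.$$
Combining the two ranges, we have
\begin{equation}\label{SPLIT}
\int_{I\setminus\ccal_u}(\Delta_gh)_-\,dx\leq CNs+CN^{2/3}\sum_{j\geq s}j^{4/3}|E_j|^{1/3}.
\end{equation}
By (\ref{VOL}) there is a constant $c_1>0$ with $|E_j|^{1/3}\leq Ce^{-2c_1j/N}$. Since $\sum_{j\geq1}j^{4/3}e^{-c_1j/N}\leq CN^{7/3}$, the last term in (\ref{SPLIT}) is at most $CN^3e^{-c_1s/N}$. We choose $s=\lceil c_1^{-1}N\log N\rceil$ and obtain
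\begin{equation}\label{LOCAL}
\int_{I\setminus\ccal_u}(\Delta_gh)_-\,dx\leq CN^2\log N .
\end{equation}
This proves Theorem \ref{BASIC}. \qed

\begin{rem}
The logarithm enters only through the choice of $s$. Suppose that $|\{x\in I:|G|\leq e^{-KN}\}|\leq N^{-4}$ for some $K\geq1$. Together with (\ref{VOL}) this gives $|E_j|^{1/3}\leq CN^{-1}e^{-cj/N}$ for $j\geq KN$. Taking $s=\lceil KN\rceil$ in (\ref{SPLIT}) then yields the bound $CKN^2$, of the conjectured order, in (\ref{LOCAL}). By the next section, the same bound holds for the critical set in $\frac12I$.
\end{rem}

\section{Proof of Theorem \ref{MAIN}}\label{PFMAIN}

We again assume (\ref{STAR}). For $s>0$ consider the truncated energy
$$W(s)=\frac1s\int_{\frac34I\cap\{h>-s\}}|\nabla h|^2\,dx .$$
Theorem \ref{MAIN} follows from the two lemmas below and \S\ref{REDUCTION}.

\subsection{Upper bound for the energy}

\begin{lem}\label{UPPER}
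$W(s)\leq CN^2\log N$ for all $s>0$.
\end{lem}

\begin{proof}
Define $\Psi(t)=t+t^2/(2s)$ for $t\geq-s$, and $\Psi(t)=-s/2$ for $t\leq-s$. This function is $C^{1,1}$, and for $t\leq0$ we have $|\Psi(t)|\leq|t|$ and $0\leq\Psi'(t)\leq1$. Recall that $h\leq0$. The function $\Psi(h)$ is constant near $\ccal_u$, so it is $C^{1,1}$ on $I$. Almost everywhere,
$$\Delta_g\Psi(h)=\Psi'(h)\,\Delta_gh+s^{-1}\,{\bf 1}_{\{h>-s\}}\,|\nabla h|_g^2 .$$
Let $0\leq\chi\leq1$ be a fixed smooth function which equals $1$ on $\frac34I$ and is supported in the interior of $I$. Multiplying by $\chi$ and integrating by parts with respect to the volume of $g$, we find
$$c\,W(s)\leq\int\Psi(h)\,\Delta_g\chi\,dV_g-\int\chi\,\Psi'(h)\,\Delta_gh\,dV_g\leq C\int_I|h|\,dx+C\int_{I\setminus\ccal_u}(\Delta_gh)_-\,dx .$$
The first integral on the right is $O(N)$ by (\ref{LONE}) with $k=0$. The second is bounded by (\ref{LOCAL}).
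\end{proof}

\subsection{Lower bound for the energy}

\begin{lem}\label{LOWER}
$\displaystyle\pi\int_{\ccal_u\cap\frac12I}m\,d\hcal^{n-2}\leq\liminf_{s\to\infty}W(s)$.
\end{lem}

\begin{proof}
By analyticity $m$ is finite. Let $S_k=\{x\in\ccal_u:m(x)=k\}$. We first recall the standard fact that $S_k$ is covered by countably many embedded analytic manifolds of dimension $n-2$.

At $x\in S_k$, the leading Taylor term of $u-u(x)$ is a homogeneous polynomial $Y\neq0$ of degree $k+1\geq2$, and $\sum a^{ij}(x)\partial_i\partial_jY=0$. Suppose that the linear forms $\partial^\alpha Y$, $|\alpha|=k$, were all proportional. Then $Y$ would be a constant times a power of one linear form, which ellipticity forbids. So two derivatives of $u$ of order $k$ have independent differentials at $x$. Both vanish on $S_k$, and their common zero set near $x$ is the required manifold.

Let $T$ be any number less than $\int_{\ccal_u\cap\frac12I}m\,d\hcal^{n-2}$. By inner regularity there are finitely many disjoint compact sets $K_i\subset S_{k_i}\cap\frac12I$, each lying in one such manifold $M_i$, with $\sum_ik_i\,\hcal^{n-2}(K_i)>T$. Consider the map
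$$(y,\theta,\rho)\mapsto y+\rho\theta,$$
where $y\in K_i$, $\theta$ runs over the circle of Euclidean unit normals to $M_i$ at $y$, and $0<\rho<\rho_0$. For small $\rho_0$ these maps are injective, have disjoint images in $\frac34I$, and have Jacobian at least $\rho/2$. Hence
\begin{equation}\label{RAYS}
W(s)\geq\frac12\sum_i\int_{K_i}\int_{S^1}\Big(\frac1s\int_0^{\rho_0}{\bf 1}_{\{h>-s\}}\,|\partial_\rho h|^2\,\rho\,d\rho\Big)\,d\theta\,d\hcal^{n-2}(y).
\end{equation}

Since $\ccal_u$ has Lebesgue measure zero, for almost every $(y,\theta)$ the analytic function $\rho\mapsto G(y+\rho\theta)$ is not identically zero. It then vanishes at $\rho=0$ to a finite order $\kappa\geq k_i$. Thus $h=\kappa\log\rho+O(1)$ and $\partial_\rho h=\kappa/\rho+O(1)$ on some interval $(0,\rho_1]$ with $\rho_1<\rho_0$. For large $s$, the set $\{h>-s\}$ contains an interval $[C'e^{-s/\kappa},\rho_1]$, where $C'$ depends on the ray but not on $s$. On this interval,
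$$\int|\partial_\rho h|^2\rho\,d\rho=\kappa^2\cdot\frac s\kappa+O(1).$$
So the expression in parentheses in (\ref{RAYS}) has lower limit at least $\kappa\geq k_i$ as $s\to\infty$. Fatou's lemma now gives
$$\liminf_{s\to\infty}W(s)\geq\pi\sum_ik_i\,\hcal^{n-2}(K_i)>\pi T .$$
As $T$ was arbitrary, the lemma follows.
\end{proof}

This completes the proof of Theorem \ref{MAIN}. \qed

\section{Eigenfunctions: Proof of Corollary \ref{EIG}}\label{PFEIG}

Normalize $\phi$ by $\sup_M|\phi|=1$, and put $u(x,t)=e^{\lambda t}\phi(x)$. This function is harmonic on $M\times\R$, which has dimension $n=d+1\geq3$. Since $\nabla u=e^{\lambda t}(\nabla\phi,\lambda\phi)$, we have $\ccal_u=\Sigma_\phi\times\R$ and $m(x,t)=\ord_x\phi-1$.

Choose finitely many analytic charts of $M$, each defined on $\{|x|<3\}$, such that the balls $\{|x|<\frac12\}$ cover $M$. In each chart $u$ solves an equation of the form (\ref{EQ}) in $B_2\subset\R^{d+1}$, with coefficients independent of $\lambda$. Interior gradient estimates give $\sup_{B_2}|\nabla u|\leq e^{C\lambda}$. By the growth estimate of Donnelly--Fefferman \cite{DF}, the supremum of $|\phi|$ over any fixed ball of $M$ is at least $e^{-C\lambda}$. Looking at $\partial_tu$ on $t=0$, we get $\sup_{B_1}|\nabla u|\geq e^{-C\lambda}$. Hence (\ref{DOUBLING}) holds with $N=C\lambda$.

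Theorem \ref{MAIN} therefore bounds the integral of $m$ over
$$\big(\Sigma_\phi\cap\{|x|<\tfrac12\}\big)\times(-\tfrac12,\tfrac12),$$
with respect to $\hcal^{d-1}$, by $C\lambda^2\log\lambda$. For any set $S\subset\R^d$ one has $\hcal^{d-2}(S)\leq C\hcal^{d-1}(S\times(-\frac12,\frac12))$, by Eilenberg's inequality \cite[2.10.25]{F}. We apply this to each level set of $\ord_x\phi$ and sum over the charts. \qed

\end{document}
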